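\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\theoremstyle{remark}
\newtheorem{note}[theorem]{Note}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\unr}{unr}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\Gr}{Gr}
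\DeclareMathOperator{\cores}{cores}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ES}{ES}
\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}
\newcommand{\Af}{\mathbf{A}_{\mathrm f}}\newcommand{\Lb}{\overline{L}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\TT}{\mathbb{T}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\br}{\mathbf{r}}\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\an}{\mathrm{an}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\title{On the Birch--Swinnerton-Dyer conjecture for Artin twists of abelian surfaces}
\author{Claude}
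\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the equivariant Birch--Swinnerton-Dyer conjecture in analytic rank $0$ for generic modular abelian surfaces over $\QQ$, twisted by any odd irreducible two-dimensional Artin representation. We also prove that the corresponding $p$-primary part of the Tate--Shafarevich group is finite for a density one set of primes $p$. No smoothness assumption on the $\GSp_4$ eigenvariety is required.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over $\QQ$, and $\rho$ an Artin representation of $\Gal(K/\QQ)$. The equivariant Birch--Swinnerton-Dyer conjecture predicts that the multiplicity of $\rho$ in $A(K)$ is the order of vanishing of $L(A,\rho,s)$ at $s=1$. For elliptic curves and odd two-dimensional $\rho$, the case of analytic rank $0$ is a theorem of Bertolini, Darmon and Rotger \cite{BDR}; Kings, Loeffler and Zerbes \cite{KLZ} extended it to Selmer groups. For abelian surfaces, Loeffler and Zerbes \cite{LZ-BSD} proved the untwisted statement on the hypothesis, among others, that $A$ is \emph{deformable}. This is a conjectural smoothness property of the $\GSp_4$ eigenvariety. They observe there that their conditional argument should extend to odd two-dimensional twists, using their work \cite{LZ} on the Bloch--Kato conjecture for cohomological representations of $\GSp_4\times\GL_2$.

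In this paper we prove the twisted statement with no hypothesis on the eigenvariety. Throughout, $\rho:\Gal(K/\QQ)\hookrightarrow\GL_2(E)$ is an odd irreducible Artin representation, with coefficients in a number field $E\subset\mathbf{C}$.

\begin{itheorem}\label{thmA}
Let $A/\QQ$ be a modular abelian surface with $\End(A_{\overline\QQ})=\ZZ$. If $L(A,\rho,1)\ne0$, then
\[ \Hom_{\Gal(K/\QQ)}\bigl(\rho,\,A(K)\otimes E\bigr)=0. \]
Moreover, for all $p$ in a set of density one, we have $H^1_{\mathrm f}(\QQ,V_pA\otimes\rho)=0$, and the $\rho$-isotypic part of $\Sha(A/K)[p^\infty]$ is finite.
\end{itheorem}

There is no condition on the conductors of $A$ and $\rho$, or on the projective image of $\rho$, which may be icosahedral. By Boxer, Calegari, Gee and Pilloni \cite{BCGP}, the hypotheses on $A$ hold for the Jacobians of a positive proportion of genus $2$ curves. As a concrete case, let $F$ be a complex cubic field. If $L(A/F,s)/L(A,s)$ is non-zero at $s=1$, then $A(F)$ and $A(\QQ)$ have the same rank.

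\begin{itheorem}\label{thmB}
Let $C$ be a modular elliptic curve over a real or imaginary quadratic field $F$, without complex multiplication and not $\overline\QQ$-isogenous to its conjugate. Suppose that $\rho|_{G_F}$ is absolutely irreducible, with non-trivial determinant. If $L(C/F,\rho,1)\ne0$, then $\rho|_{G_F}$ does not occur in $C(KF)\otimes E$, and the corresponding part of $\Sha(C/KF)[p^\infty]$ is finite for all $p$ in a set of positive density.
\end{itheorem}

We use the Euler system of Hsu, Jin and Sakamoto \cite{HJS}, its interpolation by Loeffler, Rockwood and Zerbes \cite{LRZ}, and the period pairing and regulator formula of \cite{LZ,LZ-reg}. The Euler system and the regulator formula live in regular weights, whereas $A$ has singular weight. The method of \cite{LZ,LZ-BSD} crosses this gap by moving one eigenclass along a smooth family, and then dividing the Euler system by a power of a local parameter. At a possibly singular point of the eigenvariety, the eigenclass of $A$ is not known to move in any family of eigenclasses, even after normalisation.

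Our main new input is a pair of statements about \emph{modules} over the Hecke algebra, which hold whatever its singularities.

The first, Theorem \ref{thm:lift}, lifts the coherent class of $A$ to a family which need not be an eigenfamily. The lift exists because the class lies in the top degree of a complex of Boxer and Pilloni \cite{BP}. Every period that we need treats the lift as if it were an eigenvector.

The second, Theorem \ref{thm:generate}, concerns the smallest module $X_0$ of coefficients over which the Euler system is defined. It says that, near the point attached to $A$, this module is generated by the regulators of the Euler system classes. This is a version for modules of the ``leading term argument'' of Loeffler and Zerbes \cite{LZ-GSp4,LZ}. Like theirs, it rests on the principle of Mazur and Rubin \cite{MR} that an Euler system cannot satisfy too strong a local condition.

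Together, these statements show that the complex periods of $A$ define a linear functional on $X_0$. Applying that functional gives an Euler system for $V_pA\otimes\rho$ whose bottom class detects $L(A,\rho,1)$.

\begin{remark*}
The results of \cite{LZ,BP,HJS,LRZ} that we use are stated below where they are needed. Like those papers, we rely on Arthur's classification for $\GSp_4$ \cite{GT}. We take the regulator formula in the form of \cite[Theorem 11.5.1]{LZ}. The posted version of its source \cite{LZ-reg} assumes a vanishing statement for the rigid cohomology of the Siegel threefold, inherited from an early version of \cite{LZ-GSp4}; the final version of \cite{LZ-GSp4} dispenses with that statement. Our method says nothing about even $\rho$, or about positive analytic rank.
\end{remark*}

\section{Preliminaries}

\subsection{Conventions}

We follow the conventions of \cite{LZ}, and use the numbering of its June 2021 version. In particular $H=\GL_2\times_{\GL_1}\GL_2\subset\GSp_4$. A representation of $\GSp_4$ of weight $(r_1,r_2)$ corresponds to Siegel forms of weight $(r_1+3,r_2+3)$, and a representation of $\GL_2$ of weight $t_2$ to modular forms of weight $t_2+2$.

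We write $G_F$ for the absolute Galois group of $F$, and $\Fr_\ell$ for an arithmetic Frobenius. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and $\unr(a)$ is the unramified character of $G_{\Qp}$ sending $\Fr_p$ to $a$. ``Almost all'' means all but finitely many.

\subsection{Automorphic representations}

\begin{definition}
An abelian surface $A/\QQ$ is \emph{modular} if there is a globally generic cuspidal automorphic representation $\pi$ of $\GSp_4$, of weight $(-1,-1)$ and trivial character, whose Galois representations satisfy $V(\pi)^*\cong V_pA$.
\end{definition}

We fix such an $A$, and let $N_0$ be the paramodular level of $\pi$. By Khare--Wintenberger \cite{KW}, there is a newform $g$ of weight one and some level $N_2$ with $V(g)^*\cong\rho$. Let $S$ be the set of primes dividing $N_0N_2$ or the conductor of $A$.

Outside $S$, the function $L(A,\rho,s)$ is the degree $8$ $L$-function of $\pi\times g$, with $s=1$ as its centre. By the Weil bounds, the Euler factors of $L(A,\rho,s)$ at primes in $S$ are finite and non-zero at $s=1$.

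\subsection{Admissible primes}

For a prime $p\notin S$ and an embedding $E\hookrightarrow\overline\QQ_p$, put $V=V_pA\otimes\rho$. Let $\QQ^\flat$ be the field generated by the $p$-power roots of $p$, and by the roots of unity of order prime to $S$. It is a metabelian extension of $\QQ$, unramified at $S$, and it contains $\mu_{p^\infty}$.

\begin{definition}
We say $p$ is \emph{admissible} if the following hold for every embedding of $E$:
\begin{enumerate}[{\rm({A}1)}]
\item We have $p>5$ and $p\notin S$. The surface $A$ is ordinary at $p$, and the two unit roots $\alpha,\beta$ of Frobenius are distinct.
\item The representations $A[p]$, $\bar\rho$ and $V$ are absolutely irreducible.
\item Some element of $G_{K\QQ^\flat}$ acts on $T_pA$ as $-1$.
\item There is $\tau\in G_{\QQ^\flat}$ such that $V/(\tau-1)V$ is one-dimensional.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:admissible}
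If $\End(A_{\overline\QQ})=\ZZ$, the admissible primes have density one. If $A=\operatorname{Res}_{F/\QQ}C$, with $C$ and $\rho$ as in Theorem \ref{thmB}, they include a set of positive density.
\end{proposition}

\begin{proof}
In the first case, the image of $G_\QQ$ on $T_pA$ is $\GSp_4(\Zp)$ for large $p$ \cite{Serre-IV}. Condition (A1) holds with density one, by \cite{Sawin} and Chebotarev's theorem.

The image of $G_{K\QQ^\flat}$ is a closed normal subgroup $J$ of $\Sp_4(\Zp)$. Any finite simple quotient of $\Sp_4(\Zp)/J$ is cyclic or has order at most $[K:\QQ]$. The only finite simple quotient of $\Sp_4(\Zp)$ is $\operatorname{PSp}_4(\mathbf F_p)$, so $J=\Sp_4(\Zp)$ for large $p$. This gives (A2) and (A3).

The field $K\cap\QQ^\flat$ is unramified at every prime, so it equals $\QQ$. Hence some $\tau\in G_{\QQ^\flat}$ acts on $K$ as a complex conjugation, and $\rho(\tau)$ has eigenvalues $1$ and $-1$. After multiplying $\tau$ by an element of $G_{K\QQ^\flat}$, we may suppose that it acts on $T_pA$ as a regular unipotent element. This gives (A4).

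In the second case, $G_{F(\mu_{p^\infty})}$ has image $\SL_2(\Zp)^2$ for large $p$, by \cite[\S6]{Serre72} and Faltings' isogeny theorem. As before, the same is true of $G_{FK\QQ^\flat}$, and (A2) and (A3) follow. We restrict to primes split in $F(\mu_{[K:\QQ]})$; among these, (A1) holds with density one.

The elements of $\rho(G_F)$ with determinant $\ne1$ generate this group. So one of them is non-scalar, with eigenvalues $a\ne b$ such that $ab\ne1$. Since $FK\cap\QQ^\flat=\QQ$, we can lift it to $\tau\in G_{F\QQ^\flat}$, and we can prescribe the image $(h_1,h_2)\in\SL_2(\Zp)^2$ of $\tau$ freely. Take $h_1$ non-scalar with eigenvalues $a^{\pm1}$, and $h_2$ with eigenvalues of infinite order. Then (A4) holds.
\end{proof}

From now on $p$ is admissible. We fix a sufficiently large finite extension $L/\Qp$ containing $E$, with integers $\cO$ and algebraic closure $\Lb$. We also fix an integer $c>1$ prime to $6p$ and to $S$, and put $\Sigma=S\cup\{q:q\mid pc\}$.

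\subsection{A curve in weight space}

Let $\Lambda=\cO[[1+p\Zp]]$, and let $\bu:\Zp^\times\to\Lambda^\times$ be the universal character trivial on $\mu_{p-1}$. Writing characters additively, we set
\[ \br_1=-1+6\bu,\qquad \br_2=-1+2\bu,\qquad \bt_1=-1-\bu,\qquad \bt_2=-1+5\bu. \]
Then $\bt_1+\bt_2=\br_1-\br_2-2$. So the weights $\nu=(\br_1,\br_2;\br_1+\br_2)$ and $(\bt_1,\bt_2;\br_1+\br_2)$ are compatible in the sense of \cite[\S9.4]{LZ}.

Choose a $p$-stabilisation of $g$. By Wiles \cite{Wiles}, it is a specialisation of a primitive Hida family $\cG$ of tame level $N_2$ and weight $\bt_2+2$. The coefficients of $\cG$ lie in a normal domain $B$ finite over $\Lambda$. We write $o:B\to\cO$ for the weight one point, which lies above $\bu=0$.

Since $\bar\rho$ is absolutely irreducible, $\cG$ has a Galois representation on a free $B$-module $T_\cG$ of rank $2$, specialising to $\rho$ at $o$. Over the discrete valuation ring $B_o$, it has a $G_{\Qp}$-stable direct summand $\cF^1T_\cG$ of rank one. The action on this summand is by an unramified twist of $\varepsilon^{5\bu}$, and the quotient is unramified.

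\begin{notation}
Let $\cY$ be the set of points $y:B\to\Lb$ lying above positive integers $u$ divisible by $p-1$. We write $(r_1,r_2,t_1,t_2)$ for the weights at $y$, and $\sigma_y$ for the automorphic representation generated by $\cG_y$.
\end{notation}

Every neighbourhood of $o$ contains infinitely many points of $\cY$. At these points,
\[ r_2\ge1,\qquad r_1-r_2\ge3,\qquad r_1-r_2<t_2\le r_1. \]
Thus they lie in the ``geometric'' range of \cite[\S10.6]{LZ}, while $o$ lies in the ``critical'' range.

\begin{notation}
Let $\TT$ be the polynomial algebra over $B$ in the spherical Hecke operators for $\GSp_4$ outside $\Sigma$, and the operators $\cU'_{\mathrm{Si}},\cU'_{\mathrm{Kl}}$ of \cite[\S2.6]{LZ}. Let $x:\TT\to\cO$ be the extension of $o$ given by the eigenvalues of $\pi$, with $x(\cU'_{\mathrm{Si}})=\alpha$ and $x(\cU'_{\mathrm{Kl}})=\alpha\beta$. Put $\fp=\ker x$.
\end{notation}

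The tame level $K^p$ for $\GSp_4$ is the paramodular group of level $N_0$. As in \cite[\S3.2]{LZ}, cohomology at this level is defined using a neat normal subgroup.

\subsection{Selmer groups}

Let $\cN$ be the set of square-free products of primes $\ell\notin\Sigma$ with $\ell\equiv1\bmod p$. For $m\in\cN$, let $\QQ(m)$ be the maximal $p$-extension of $\QQ$ in $\QQ(\mu_m)$, and $\Delta_m$ its Galois group. A \emph{pair} $(m,\chi)$ consists of an $m\in\cN$ and a character $\chi:\Delta_m\to\Lb^\times$, not necessarily primitive. We put $V_\chi=V\otimes\chi^{-1}$.

As a representation of $G_{\Qp}$, the space $V_pA\otimes L$ has a decreasing filtration $\cF^\bullet$ with graded pieces
\[ \Gr^0=\unr(\alpha),\quad \Gr^1=\unr(\beta),\quad \Gr^2=\varepsilon\unr(\beta^{-1}),\quad \Gr^3=\varepsilon\unr(\alpha^{-1}). \]
Let $\cF^1\rho$ be the fibre of $\cF^1T_\cG$ at $o$. Following \cite[\S11.2]{LZ}, we define subspaces of $V$ of dimensions $4$ and $5$:
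\begin{equation}\label{eq:filtration}
 \cF^{(f)}=\cF^2\otimes\rho,\qquad \cF^{(e)}=\cF^{(f)}+\cF^1\otimes\cF^1\rho.
\end{equation}

For $\cF$ equal to either of these, let $\Sel_\cF(V_\chi)$ be the space of global classes, unramified outside $\Sigma$ and $m$, whose localisation at $p$ comes from $H^1(\Qp,\cF V_\chi)$. We define $\Sel_{\cF^\perp}(V_\chi^*(1))$ similarly.

\begin{lemma}\label{lem:selmer}\
\begin{enumerate}[{\rm(i)}]
\item For $q\ne p$, the groups $H^i(\QQ_q,V_\chi)$ and $H^i(\QQ_q,V_\chi^*(1))$ vanish for all $i$.
\item For any $G_{\Qp}$-subquotient $W$ of $V_\chi$, we have $H^0(\Qp,W)=H^2(\Qp,W)=0$ and $\dim H^1(\Qp,W)=\dim W$.
\item We have $\dim\Sel_\cF(V_\chi)-\dim\Sel_{\cF^\perp}(V_\chi^*(1))=\dim\cF-4$.
\item We have $\Sel_{\cF^{(f)}}(V_\chi)=H^1_{\mathrm f}(\QQ,V_\chi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $V_\chi$ and $V_\chi^*(1)$ are Artin twists of $V_pA$, and $A$ has finite torsion over any finite extension of $\QQ_q$. So (i) follows from local duality and the Euler characteristic formula.

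At $p$, each constituent of $V_\chi$ is $\unr(\theta)$ or $\varepsilon\unr(\theta^{-1})$, with $\theta$ a Weil number of absolute value $p^{1/2}$. None is $1$ or $\varepsilon$, which gives (ii). It also shows that $H^1_{\mathrm f}(\Qp,V_\chi)$ has dimension $4$ and contains $H^1(\Qp,\cF^{(f)}V_\chi)$, which gives (iv).

Part (iii) is the Greenberg--Wiles formula, since complex conjugation fixes a $4$-dimensional subspace of $V_\chi$.
\end{proof}

\section{Coherent cohomology in singular weight}

\subsection{Summary of higher Coleman theory}

All the coherent cohomology of $\GSp_4$ that we use is cuspidal, has sign $-$, and has finite slope; we drop these decorations. Let $w_0,\dots,w_3$ be the Kostant representatives, indexed by length. For an algebraic weight $\lambda=(r_1,r_2;r_1+r_2)$, put $\kappa_1(\lambda)=(r_1,-r_2-2;r_1+r_2)$.

Let $\cU_i$ be the preimage, under the Hodge--Tate period map, of the tube of the union of the Bruhat cells $w_j$ with $j\ge i$. These form a decreasing chain of open subsets of the compactified Siegel threefold $\cU_0$, and we put $\cU_4=\varnothing$. The overconvergent complex $R\Gamma_{w_i}(\kappa)$ is the cohomology of $\cU_i$ with supports in $\cU_i-\cU_{i+1}$. (Our $\cU_1$ is denoted $\cU_0^G$ in \cite{LZ}.) We write $R\Gamma_{w_1,\an}$ for the locally analytic complex.

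\begin{proposition}[Boxer--Pilloni]\label{prop:BP}\
\begin{enumerate}[{\rm(i)}]
\item For every $\kappa$ dominant for the Siegel Levi, $R\Gamma_{w_i}(\kappa)$ is concentrated in degrees $[0,3-i]$.
\item For every weight $\lambda$ valued in an affinoid algebra, $R\Gamma_{w_1,\an}(\lambda)$ is concentrated in degrees $[0,2]$. Locally on weight space, its parts of bounded slope are perfect complexes, compatible with base change.
\item For $\lambda$ algebraic with $r_1\ge r_2\ge-1$, there is an exact triangle
\[ R\Gamma_{w_1,\an}(\lambda')\longrightarrow R\Gamma_{w_1,\an}(\lambda)\longrightarrow R\Gamma_{w_1}(\kappa_1(\lambda)) \]
for another algebraic weight $\lambda'$. The second map is Hecke-equivariant.
\item If $r_2\ge0$ and $r_1-r_2\ge3$, the ordinary part of $R\Gamma_{w_1,\an}(\lambda)$ is that of the classical cohomology of weight $\kappa_1(\lambda)$ and Iwahori level.
\end{enumerate}
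\end{proposition}

For (i), see \cite[\S1.2]{BP}, and for (ii), \cite[\S6, especially Theorem 6.6.1]{BP}. Part (iii) is the BGG resolution of \cite[Theorem 6.5.5]{BP}, which has two terms because the Levi has semisimple rank one. Part (iv) is made explicit in \cite[\S\S3.3--3.4]{LZ}.

Let $U$ be a connected affinoid neighbourhood of $o$ in the rigid space attached to $B$. It is a smooth curve. By (ii), after shrinking $U$, the slope $\le0$ part of $H^2_{w_1,\an}(\nu_U)$ is a finite $\cO(U)$-module. Its formation commutes with specialisation, since $2$ is the top degree. Shrinking again, we may split it according to the eigensystems in its fibre at $o$.

\begin{definition}
Let $M$ be the $\TT$-stable direct summand of $H^2_{w_1,\an}(\nu_U)$ whose fibre at $o$ is the generalised $x$-eigenspace in $H^2_{w_1,\an}(\nu_o)$.
\end{definition}

We make no assumption on the structure of $M$.

\subsection{Period functionals}

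Let $\gamma\in\GSp_4(\Af^p)$. Let $f$ be a family of overconvergent modular forms for $H$ over $U$, of weight $(\bt_1+2,\bt_2+2)$, any tame level, and Iwahori level $p^2$. We allow a finite extension of $L$ as coefficients. By \cite[Proposition 9.5.1 and Theorem 9.6.2]{LZ}, there is an $\cO(U)$-linear form
\[ \ell_{\gamma,f}(\xi)=\bigl\langle\hat\iota^*(\gamma\cdot\xi),\,f\bigr\rangle \]
on $M$. It commutes with specialisation. In weight $o$, it is compatible with the pullback $\hat\iota^*$ on overconvergent cohomology, and with Serre duality on the Shimura variety of $H$.

\begin{definition}
A \emph{period functional} is a finite $\cO(U)\otimes_L\Lb$-linear combination of forms $\ell_{\gamma,f}$ for which the specialisation $f_o$ is a classical modular form.
\end{definition}

The relevant families $f$ are the prime-to-$p$ translates and twists of
\begin{equation}\label{eq:f}
 \cE^{\Phi}(0,\bt_1+1)\boxtimes\cG^{[p]},
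\end{equation}
where $\cG^{[p]}$ is the $p$-depletion of $\cG$, and $\cE^\Phi$ is the Eisenstein family of \cite[\S10.1]{LZ}. At $o$, both factors are classical forms of weight one.

\subsection{Lifting the classical class}

Put $\kappa=\kappa_1(\nu_o)$. Since $\alpha\ne\beta$, the $p$-stabilisation $x$ is $p$-regular. So the new vector of $\pi$ gives an $x$-eigenclass $\eta\in H^2(\cU_0,\kappa)$ \cite[\S2.8]{LZ}.

We work at Iwahori level $p^t$ for a fixed large $t$. The trace maps identify the finite-slope parts for different $t$, compatibly with $\hat\iota^*$ \cite[\S6.5]{LZ}.

\begin{theorem}\label{thm:lift}
There is $\tilde\eta\in M$ such that, whenever $f_o$ is classical,
\[ \ell_{\gamma,f}(a\tilde\eta)(o)=x(a)\cdot\bigl\langle\hat\iota^*(\gamma\cdot\eta),\,f_o\bigr\rangle\qquad\text{for all }a\in\TT. \]
Here the pairing on the right is classical Serre duality. In particular, every period functional $\ell$ satisfies $\ell(a\tilde\eta)(o)=x(a)\,\ell(\tilde\eta)(o)$.
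\end{theorem}

\begin{proof}
Consider the Hecke-equivariant maps
\begin{equation}\label{eq:surj}
 H^2_{w_1,\an}(\nu_o)\longrightarrow H^2_{w_1}(\kappa)\longrightarrow H^2(\cU_1,\kappa).
\end{equation}
The first is surjective, by parts (ii) and (iii) of Proposition \ref{prop:BP}. The cokernel of the second embeds in $H^2(\cU_2,\kappa)$. But $R\Gamma(\cU_2,\kappa)$ is an extension of $R\Gamma_{w_3}(\kappa)$ by $R\Gamma_{w_2}(\kappa)$, and both lie in degrees $\le1$ by part (i). So the second map is surjective too.

Passing to generalised $x$-eigenspaces, we find $\tilde\eta\in M$ whose image in $H^2(\cU_1,\kappa)$ is $\eta|_{\cU_1}$. The image of $a\tilde\eta$ is then $x(a)\,\eta|_{\cU_1}$.

The morphism $\hat\iota$ sends the whole compactified Shimura variety of $H$ into $\cU_1$. By \cite[Propositions 6.3.1--6.3.3]{LZ}, pullback along $\hat\iota$ commutes with forgetting supports. If $f_o$ is classical, the pairing with $f_o$ also factors through forgetting supports. Hence $\xi\mapsto\ell_{\gamma,f}(\xi)(o)$ is the composite of \eqref{eq:surj} with the linear form
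\[ H^2(\cU_1,\kappa)\longrightarrow\Lb,\qquad \zeta\longmapsto\bigl\langle\hat\iota^*(\gamma\cdot\zeta),f_o\bigr\rangle. \]
Here we have used that all these maps commute with $\GSp_4(\Af^p)$. Taking $\xi=a\tilde\eta$ gives the result.
\end{proof}

\subsection{The central value}

For the rest of the paper we suppose that $L(A,\rho,1)\ne0$.

\begin{proposition}\label{prop:central}
There are tame test data $(\gamma_S,\Phi_S)$ at $S$, in the sense of \cite[\S10.2]{LZ}, such that $\ell_{\gamma_S,f}(\tilde\eta)(o)\ne0$. Here $f$ is the family \eqref{eq:f} for $\Phi_S$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:lift}, the value is the classical pairing $\langle\hat\iota^*(\gamma_S\cdot\eta),f_o\rangle$. This is Novodvorsky's zeta integral, and it is evaluated in the proof of \cite[Theorem 10.7.3]{LZ}, following \cite{LPSZ}. That computation allows $r_1\ge r_2\ge-1$ and $t_1,t_2\ge-1$, and it involves only the classical forms. Up to a non-zero constant, the result is
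\[ Z_S\cdot L(A,\rho,1)\cdot\prod_{\theta}\bigl(1-\theta^{-1}\bigr)\prod_{\theta'}\bigl(1-p^{-1}\theta'\bigr). \]
Here $\theta$ and $\theta'$ run respectively over the unit and non-unit products of a Hecke parameter of $\pi$ and one of $g$. They have complex absolute value $p^{1/2}$, so both products are non-zero.

The factor $Z_S$ is a product of local zeta integrals, each divided by its local $L$-factor. It is non-zero for suitable test data, because the $L$-factor generates the fractional ideal of zeta integrals \cite[\S10.3]{LZ}.
\end{proof}

We fix such test data. Note that the proposition shows that $M$ is not a torsion $\cO(U)$-module.

\section{Families of cohomology classes}

\subsection{Galois representations}

For $y\in\cY$, let $\Pi(y)$ be the set of globally generic cuspidal representations $\pi'$ of $\GSp_4$ such that:
\begin{itemize}
\item $\pi'$ has weight $(r_1,r_2)$ and trivial character;
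\item the space $W(\pi')$ of $K^p$-invariants in the Whittaker model of $(\pi'_{\mathrm f})^{p}$ is non-zero;
\item $\pi'$ is unramified and ordinary at $p$, and the resulting character of $\TT$ is congruent to $x$.
\end{itemize}
We call these characters of $\TT$ the \emph{classical points}, and write $a\mapsto a(\pi')$ for them.

These are the only representations contributing to the cohomology of weight $y$ and level $K^p\operatorname{Iw}(p)$ with eigensystem congruent to $x$. Indeed, the irreducibility of $A[p]$ excludes boundary, CAP and endoscopic contributions. At paramodular level, only generic members of local packets contribute \cite[\S2.7]{LZ}. Finally, since $r_1>r_2>0$, an ordinary representation with Iwahori invariants is unramified, and its ordinary subspace is a line.

By the control theorem of \cite[\S2]{LRZ}, the ordinary \'etale cohomology of the Siegel tower is computed by a perfect complex over the Iwasawa algebra. Base-change this complex to $B$, take $H^3$, localise at the maximal ideal containing $\fp$, and divide by the $B$-torsion. This gives a finite torsion-free $B$-module $N$, with commuting actions of $\TT$ and $G_\QQ$. We normalise these as in \cite[\S11.1]{LZ}, so that for almost all $y\in\cY$,
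\begin{equation}\label{eq:control}
 N\otimes_{B,y}\Lb\cong\bigoplus_{\pi'\in\Pi(y)}V(\pi')^*\otimes W(\pi')^*.
\end{equation}
Let $R$ be the image of $\TT$ in $\End_B(N)$. It is finite over $B$, and it is reduced by \eqref{eq:control}.

We write $S^2(\pi')$ for the one-dimensional multiplicity space of $\pi'$ in coherent $H^2$.

\begin{lemma}\label{lem:fibres}
After shrinking $U$, the fibre $M_y$ embeds $\TT$-equivariantly in $\bigoplus_{\pi'\in\Pi(y)}S^2(\pi')\otimes W(\pi')$ for almost all $y\in\cY\cap U$.
\end{lemma}

\begin{proof}
Let $a\in\TT$. Its characteristic polynomial on $M/M_{\mathrm{tors}}$ specialises at $o$ to a polynomial whose only root is $x(a)$. So after shrinking $U$, its eigenvalues at all points of $U$ are congruent to $x(a)$.

Applying this to the two operators at $p$, we see that $M_y$ is ordinary, hence classical by Proposition \ref{prop:BP}(iv). By the degeneration of the BGG spectral sequence \cite[Chapter VI]{FC}, its eigensystems occur in compactly supported Betti cohomology.

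At a fixed level, only finitely many mod $p$ eigensystems occur in Betti cohomology as the algebraic coefficients vary. Choose finitely many operators which distinguish the reduction of $x$ from all the others, and apply the first paragraph to these. Then every eigensystem in $M_y$ is congruent to $x$, as required.
\end{proof}

\begin{proposition}\label{prop:typic}
The character $x$ factors through $R$. There is a free $R$-module $T_\pi$ of rank $4$ with a $G_\QQ$-action, specialising to $V(\pi')^*$ at classical points and to $V_pA$ at $x$. Moreover
\[ N\cong T_\pi\otimes_RX \]
for a finite $R$-module $X$, torsion-free over $B$, with trivial Galois action.
\end{proposition}

\begin{proof}
If $a\in\TT$ maps to $0$ in $R$, it kills $M_y$ for infinitely many $y$, and so it kills $M/M_{\mathrm{tors}}$. This module is non-zero by Proposition \ref{prop:central}, so $x(a)=0$.

The compact ring $R$ embeds in the product of its classical specialisations, and it contains the traces of Frobenius. By Chebotarev's theorem, these traces extend to a continuous pseudocharacter valued in $R$. Its reduction is that of $A[p]$, so it comes from a representation $T_\pi$ by \cite{Rouquier}.

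The map $R[G_\QQ]\to\End_R(T_\pi)$ is surjective by Nakayama's lemma. Its kernel kills the spaces \eqref{eq:control}, and hence kills $N$. So $N$ is a module over $\End_R(T_\pi)$, and the last assertion is Morita equivalence.
\end{proof}

We put
\[ T=T_\pi\otimes_BT_\cG(-1-\br_1). \]
This is a free $R$-module of rank $8$, whose specialisation at $x$ is a lattice in $V$. For a finite $R$-module $Y$, we write $\overline Y=Y_\fp\otimes_L\Lb$. Thus $\overline R$ is a local ring with residue field $\Lb$.

\begin{note}\label{note:density}
The module $X[1/p]$ is projective over the Dedekind domain $B[1/p]$. So an element of $X$ which vanishes at almost all classical points is zero. Any finite set of elements of $\overline X$, or of identities between them, is defined after a finite extension of $L$ and the inversion of some $b\in\TT-\fp$. It can then be specialised at the classical points with $b(\pi')\ne0$.
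\end{note}

\subsection{Euler system classes}

Global cohomology over $\QQ(m)$ and its cyclotomic extensions is always taken with ramification restricted to $\Sigma$ and the primes dividing $m$.

\begin{lemma}\label{lem:complex}
Let $F'$ be a finite extension of $\QQ$ contained in $\QQ(m)(\mu_{p^\infty})$. There is a map of finite free modules $R^i\to R^j$ such that
\[ H^1(F',T\otimes_RY)=\ker(Y^i\to Y^j), \]
functorially in the finite $R$-module $Y$.
\end{lemma}

\begin{proof}
The complex $R\Gamma(F',T)$ is perfect, with amplitude $[0,2]$, and commutes with derived tensor products \cite[Chapters 3 and 4]{Nekovar}. By (A3), the residual representation of $T$ has no $G_{F'}$-invariants. So a minimal free representative is concentrated in degrees $1$ and $2$.
\end{proof}

Let $\Gamma$ be the Galois group of the cyclotomic $\Zp$-extension. We use Shapiro's lemma freely, with Galois acting on group rings by the inverse of the tautological character. Put
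\[ P_\ell(Z)=\det(1-Z\Fr_\ell\mid T)\in R[Z]. \]

\begin{theorem}[Hsu--Jin--Sakamoto, Loeffler--Rockwood--Zerbes]\label{thm:ES}
Associated with $c$ and $(\gamma_S,\Phi_S)$, there are classes
\[ \bz_m\in H^1\bigl(\QQ,(T\otimes_RX)[[\Delta_m\times\Gamma]]\bigr),\qquad m\in\cN, \]
whose specialisations at almost all classical points are the Euler systems of \cite{HJS} for $\pi'\times\sigma_y$. If $m\ell\in\cN$ with $\ell$ prime, then
\[ \cores(\bz_{m\ell})=P_\ell(\ell^{-1}\sigma_\ell^{-1})\,\bz_m, \]
where $\sigma_\ell\in\Delta_m\times\Gamma$ is the arithmetic Frobenius.
\end{theorem}

These are the classes used in \cite[\S11.5]{LZ}, before projection to a single $\GSp_4$ family. They are obtained from the classes of \cite{LRZ} in the cohomology of the Shimura tower, by projecting to $N\otimes T_\cG$. The norm relation is the main theorem of \cite{HJS} at each classical point. It follows for the families by Lemma \ref{lem:complex} and Note \ref{note:density}.

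We write $z_m\in H^1(\QQ(m),T\otimes X)$ for the image of $\bz_m$ under $\Gamma\to1$, and $z_m^\chi$ for its $\chi$-component.

\subsection{Localisation at $p$}

At each classical point, $T_\pi|_{G_{\Qp}}$ has an ordinary filtration \cite{Urban}. Its graded pieces are the specialisations of the $R$-valued characters
\[ \delta_0=\unr(\cU'_{\mathrm{Si}}),\qquad \delta_1=\varepsilon^{2\bu}\unr(\cU'_{\mathrm{Kl}}/\cU'_{\mathrm{Si}}),\qquad \delta_{3-i}=\varepsilon^{1+8\bu}\delta_i^{-1}. \]

Since $\alpha\ne\beta$, there is a Frobenius lift $\phi$ such that the $\delta_i(\phi)$ are distinct modulo $\fp$. Then $(T_\pi)_\fp$ is the direct sum of four eigenlines for $\phi$. Let $\cF^i$ be the sum of those of index $\ge i$. It is stable under $G_{\Qp}$, since the relevant matrix entries vanish at the classical points.

Thus \eqref{eq:filtration} defines direct summands $\cF^{(f)}\subset\cF^{(e)}$ of $T_\fp$. Their quotient is
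\[ \Gr=\varepsilon^{\bu}\unr(\vartheta)\quad\text{for some }\vartheta\in R^\times. \]

Let $W$ be any quotient of two terms of the chain $0\subset\cF^{(f)}\subset\cF^{(e)}\subset\overline T$, twisted by $\chi^{-1}$. By Lemma \ref{lem:selmer}(ii), the complex $R\Gamma(\Qp,W)$ is a free $\overline R$-module, of the same rank as $W$, placed in degree $1$. Hence, for every finite $R$-module $Y$,
\begin{equation}\label{eq:localfree}
 R\Gamma(\Qp,W\otimes\overline Y)=H^1(\Qp,W)\otimes\overline Y\,[-1].
\end{equation}

\begin{lemma}\label{lem:localcond}
The class $\loc_p(z_m^\chi)$ lies in $H^1(\Qp,\cF^{(e)}\otimes\chi^{-1})\otimes\overline X$.
\end{lemma}

\begin{proof}
At a classical point, the class comes from motivic cohomology, so it lies in $H^1_{\mathrm g}$; compare \cite[\S11.5]{LZ}. The constituents of $T/\cF^{(e)}$ at such a point are unramified twists of $\varepsilon^{-u}$, $\varepsilon^{-4u}$ and $\varepsilon^{-6u}$. So $H^1_{\mathrm g}$ of this quotient is zero. Now apply \eqref{eq:localfree} and Note \ref{note:density}.
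\end{proof}

The Perrin-Riou map of \cite[Theorem 8.2.3]{KLZ} is defined for arbitrary $p$-adically complete unramified modules, and is functorial in them. As in \cite[\S11.3]{LZ}, it gives a map of free rank one $\overline R$-modules
\[ \cL_\chi:H^1(\Qp,\Gr\otimes\chi^{-1})\longrightarrow\overline{\mathbf D(\unr(\vartheta))}\otimes\mathbf D_{\mathrm{cris}}(\chi^{-1}). \]
At $x$ it is the dual exponential, multiplied by Euler factors which are non-zero by the Weil bounds. So $\cL_\chi$ is an isomorphism. We identify its target with $\overline R$ by fixing a basis of $\mathbf D(\unr(\vartheta))$ once and for all, and a basis of $\mathbf D_{\mathrm{cris}}(\chi^{-1})$ for each $\chi$.

\begin{definition}
The \emph{regulator} of the pair $(m,\chi)$ is
\[ s_{m,\chi}=(\cL_\chi\otimes1)\bigl(\loc_p z_m^\chi\bmod\cF^{(f)}\bigr)\in\overline X. \]
\end{definition}

\subsection{Reciprocity laws}

We recall the regulator formula of Loeffler and Zerbes \cite[Theorem 11.5.1]{LZ}. Let $\pi'\times\sigma$ be unramified and ordinary at $p$, with $\pi'$ of general type and with the weights of a point of $\cY$. Choose $v\in S^2(\pi')$ and $\omega\in S^0(\sigma)$; we view these as maps from Whittaker models to coherent cohomology. Let $(w,\Phi,w')$ be test data away from $p$, and $z(w,\Phi,w')$ the corresponding $p$-stabilised class. Then
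\begin{equation}\label{eq:LZreg}
 \Bigl\langle\cL\bigl(z(w,\Phi,w')\bigr),\ \ES^2(v)\otimes\ES^0(\omega)\Bigr\rangle
 =\Bigl\langle\hat\iota^*v(w),\ \cE^\Phi(0,t_1+1)\boxtimes\omega(w')^{[p]}\Bigr\rangle.
\end{equation}
Here $\ES^2$ and $\ES^0$ are the comparison isomorphisms for the individual representations $\pi'$ and $\sigma$ \cite[\S11.4]{LZ}. The formula is stated in \emph{loc.~cit.}~for translates of new vectors; it extends to all test data by linearity and $H(\Af^p)$-equivariance.

The extension to the fields $\QQ(m)$ is noted in the proof of \cite[Theorem 11.7.1]{LZ}. We need it in the following form.

\begin{proposition}\label{prop:reciprocity}
There are period functionals $\ell_{m,\chi}$, with $\ell_{1,1}(\tilde\eta)(o)\ne0$, having the following property. To each classical point $\pi'$ above $U$, outside a finite set, and each $\xi\in S^2(\pi')\otimes W(\pi')$, one can attach a linear form $w_\xi$ on the fibre of $X$ at $\pi'$. This form is \emph{independent of $(m,\chi)$}, and for each pair,
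\[ w_\xi(s_{m,\chi})=\ell_{m,\chi}(\xi) \]
at almost all classical points where $s_{m,\chi}$ is defined.
\end{proposition}

\begin{proof}
Write $\xi=v\otimes w$, and let $\omega\in S^0(\sigma_y)$ be the vector given by $\cG_y$. By \eqref{eq:control}, a choice of isomorphism between the fibre of $T_\pi$ and $V(\pi')^*$ identifies the fibre of $X$ with $W(\pi')^*$. We define $w_\xi$ to be evaluation at $w$, multiplied by the value of $\ES^2(v)\otimes\ES^0(\omega)$ on our basis of $\mathbf D(\unr(\vartheta))$.

For $m=1$, the assertion is \eqref{eq:LZreg}. Up to a non-zero constant, $\ell_{1,1}$ is the functional of Proposition \ref{prop:central} multiplied by the smoothing factor of the Eisenstein class. This factor is $c^2-c^{1-\bu}\zeta$ for a root of unity $\zeta$, and it does not vanish at $o$.

For general $m$, the class $z_m$ is defined in \cite{HJS} by the same symbol map, with different test data at the primes dividing $m$. These data are finite sums of translates, and they depend on the weights only through powers of those primes, which interpolate in $B$. The base change to $\QQ(\mu_m)$ is realised by imposing the level condition $\det\equiv1\bmod m$.

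Taking the $\chi$-component therefore amounts to multiplying the $\GL_2$ vector by the corresponding locally constant function of the determinant. So the specialisation of $z_m^\chi$ is a finite sum of classes $z(\gamma w,\Phi,w')$ for the representation $\pi'\times(\sigma_y\otimes\chi^{-1})$, multiplied by a smoothing factor in $B\otimes\Lb$.

Apply \eqref{eq:LZreg} to this representation. For its de Rham vector, take the product of $\omega$ with our basis of $\mathbf D_{\mathrm{cris}}(\chi^{-1})$. We may do so because both sides of \eqref{eq:LZreg} are linear in that vector. The left-hand side becomes $w_\xi(s_{m,\chi})$.

The right-hand side is a sum of pairings of translates of $\xi$ against translates of $\cE^\Phi(0,t_1+1)\boxtimes(\cG_y^{[p]}\otimes\chi^{-1})$, with coefficients interpolating in $B\otimes\Lb$. It is thus the specialisation of a period functional, which we take as $\ell_{m,\chi}$.
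\end{proof}

Put
\[ \lambda_{m,\chi}=\ell_{m,\chi}(\tilde\eta)(o)\in\Lb. \]
These numbers are classical periods of $\pi\times g$ and its twists, and $\lambda_{1,1}\ne0$. They satisfy every linear relation that the regulators do:

\begin{theorem}\label{thm:relations}
Let $i$ run over a finite set of pairs, and let $a_i\in\overline R$. If $\sum_ia_is_i=0$ in $\overline X$, then $\sum_ix(a_i)\lambda_i=0$.
\end{theorem}

\begin{proof}
After enlarging $L$ and clearing denominators, we may suppose that the $a_i$ lie in $\TT$. Choose $b\in\TT-\fp$ so that the $s_i$ are defined, and the relation holds, after inverting $b$. Consider the $\cO(U)$-linear form on $M$ given by
\[ \ell(\xi)=\sum_i\ell_i(b\,a_i\,\xi). \]

For almost all $y\in\cY\cap U$, Lemma \ref{lem:fibres} shows that $M_y$ is spanned by eigenvectors $\xi$ belonging to classical points $\pi'$. If $b(\pi')=0$, then $\ell(\xi)=0$. Otherwise, Proposition \ref{prop:reciprocity} gives
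\[ \ell(\xi)=b(\pi')\sum_ia_i(\pi')\,w_\xi(s_i)=b(\pi')\,w_\xi\Bigl(\sum_ia_is_i\Bigr)=0. \]
So every function in the image of $\ell$ has infinitely many zeros on the connected smooth affinoid curve $U$. Hence $\ell=0$.

By Theorem \ref{thm:lift}, we obtain
\[ 0=\ell(\tilde\eta)(o)=x(b)\sum_ix(a_i)\lambda_i, \]
and $x(b)\ne0$.
\end{proof}

\section{The module of leading terms}

\subsection{Definition}

By Lemma \ref{lem:complex}, each $z_m$ is a vector with finitely many coordinates in $X$.

\begin{definition}
Let $X_0$ be the set of $v\in X$ such that, for some $b\in R-\fp$, the element $bv$ lies in the $R$-span of the coordinates of all the $z_m$, $m\in\cN$.
\end{definition}

This is a finite $R$-module, and elements of $R-\fp$ act injectively on $X/X_0$. By Lemma \ref{lem:complex}, each $z_m$ comes from a unique class in $H^1(\QQ(m),T\otimes X_0)$. By \eqref{eq:localfree}, Lemma \ref{lem:localcond} remains true for these classes, and $s_{m,\chi}\in\overline X_0$.

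A \emph{functional at $x$} will mean an $R$-linear map $\mu:X_0\to\Lb$, where $R$ acts on $\Lb$ through $x$. Its image is a finite $\cO$-module. So after scaling $\mu$ and enlarging $L$, all the classes $\mu(z_m)$ lie in the cohomology of one lattice in $V$.

\begin{lemma}\label{lem:functional}
Let $\mu$ be a functional at $x$.
\begin{enumerate}[{\rm(i)}]
\item Each $\mu(z_m^\chi)$ lies in $\Sel_{\cF^{(e)}}(V_\chi)$. It lies in $\Sel_{\cF^{(f)}}(V_\chi)$ if and only if $\mu(s_{m,\chi})=0$.
\item If $\mu\ne0$, then $\mu(z_m^\chi)\ne0$ for some pair $(m,\chi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lem:localcond}, since $\cL_\chi$ is an isomorphism. For (ii), suppose that all the $\mu(z_m^\chi)$ vanish. Then $\mu(z_m)=0$ in $H^1(\QQ(m),V\otimes\Lb)$ for every $m$. By Lemma \ref{lem:complex}, $\mu$ kills the coordinates of every $z_m$, and so $\mu=0$.
\end{proof}

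\subsection{A congruence}

The classes $\mu(z_m)$ need not extend up the cyclotomic tower, since $X_0$ was defined using only its bottom layer. The tower is normally used to prove a congruence at the Kolyvagin primes \cite[\S4.8]{Rubin}. We show that this congruence descends to $X_0$.

\begin{proposition}\label{prop:congruence}
Let $m\ell\in\cN$ with $\ell$ prime. There is $a\in R[\Delta_m]$ such that the class
\[ \tilde z=z_{m\ell}+a\cdot\res(z_m)\in H^1\bigl(\QQ(\ell),(T\otimes X_0)[\Delta_m]\bigr) \]
has corestriction $P_\ell(\sigma_\ell^{-1})z_m$, and has trivial localisation at the prime $\lambda$ of $\QQ(\ell)$ above $\ell$.
\end{proposition}

\begin{proof}
Let $d=[\QQ(\ell):\QQ]$. Since $d\mid\ell-1$, the element
\[ \mathbf a=d^{-1}\bigl(P_\ell(\sigma_\ell^{-1})-P_\ell(\ell^{-1}\sigma_\ell^{-1})\bigr) \]
lies in $R[[\Delta_m\times\Gamma]]$. The class $\tilde\bz=\bz_{m\ell}+\mathbf a\res(\bz_m)$ has corestriction $P_\ell(\sigma_\ell^{-1})\bz_m$.

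Put $Y=(T\otimes X)[[\Delta_m\times\Gamma]]$. For any finite unramified $G_{\QQ_\ell}$-module $Y'$ of $p$-power order, $\Fr_\ell-1$ is injective on $Y'[[\Gamma]]$. Indeed, a power of $\Fr_\ell$ acts trivially on $Y'$ and has infinite order in $\Gamma$. Passing to the limit, $\Fr_\ell-1$ is injective on $Y(-1)$ and on $Y/p$.

The first fact shows that all local classes are unramified. As $\QQ(\ell)$ is totally ramified at $\ell$, we get
\[ H^1(\QQ(\ell)_\lambda,Y)=Y/(\Fr_\ell-1)Y=H^1(\QQ_\ell,Y), \]
with corestriction given by multiplication by $d$. The second fact shows that this group has no $p$-torsion, since $Y$ has none. It is killed by $P_\ell(\sigma_\ell^{-1})$, which is the determinant of $1-\Fr_\ell$. Hence $d\cdot\loc_\lambda\tilde\bz=0$, and so $\loc_\lambda\tilde\bz=0$.

Now project along $\Gamma\to1$ to obtain $\tilde z$. Its localisation vanishes with coefficients in $X$. With coefficients in $X_0$, it therefore comes from
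\[ H^0\bigl(\QQ(\ell)_\lambda,(T\otimes X/X_0)[\Delta_m]\bigr). \]
This group is killed by $\det(1-\Fr_\ell^{\#\Delta_m}\mid T)$, which lies outside $\fp$ by the Weil bounds. Such an element acts injectively on $X/X_0$, so the group is zero.
\end{proof}

\subsection{Kolyvagin's argument}

The next result is Kolyvagin's argument with a single auxiliary prime. We give the proof, because the versions with local conditions in the literature assume either a cyclotomic tower or a residual hypothesis at $p$. We avoid both by making $p$ split in the auxiliary fields.

\begin{proposition}\label{prop:kolyvagin}
Let $\cF$ be $\cF^{(e)}$ or $\cF^{(f)}$. Let $\mu$ be a functional at $x$ such that $\mu(z_n^\psi)\in\Sel_\cF(V_\psi)$ for all pairs $(n,\psi)$. If $\mu(z_m^\chi)\ne0$, then
\[ \Sel_{\cF^\perp}(V_\chi^*(1))=0\qquad\text{and}\qquad\dim\Sel_\cF(V_\chi)=\dim\cF-4. \]
\end{proposition}

\begin{proof}
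By Lemma \ref{lem:selmer}(iii), it suffices to prove the first assertion. We may suppose that $\chi$ and $\mu$ take values in $\cO$. Let $T_0\subset V_\chi$ be the lattice obtained from $T$, and put $z=\mu(z_m^\chi)\in H^1(\QQ,T_0)$.

Suppose that $\Sel_{\cF^\perp}(V_\chi^*(1))$ contains a non-zero class $z^*$. After scaling, it lies in $H^1(\QQ,T_0^*(1))$. By Lemma \ref{lem:selmer}(i), we may scale again so that it is locally trivial at each prime $q\ne p$ in $\Sigma$ or dividing $m$. We choose cocycles representing $z$ and $z^*$, and a generator of $\Zp(1)$.

\emph{Step 1: a derivative class.} Let $k\ge1$. Let $\ell\notin\Sigma$ be a prime not dividing $m$, which splits completely in $\QQ(\mu_{p^k},p^{1/p^k})$, and for which $P=\det(1-\Fr_\ell\mid T_0)$ is divisible by $p^k$. Let $F_\ell\subset\QQ(\ell)$ be the subfield of degree $p^k$, and $D$ its Galois group. Since $p$ is a $p^k$-th power modulo $\ell$, it splits completely in $F_\ell$.

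Apply $\mu$ and $\chi$ to the class of Proposition \ref{prop:congruence}, and corestrict to $F_\ell$. We obtain $z_\ell\in H^1(\QQ,T_0\otimes\cO[D])$, with augmentation $Pz$ and with trivial localisation at $\ell$.

Let $I\subset\cO[D]$ be the augmentation ideal, and put $T_1=T_0\otimes\cO[D]/I^2$. A generator of $D$ gives an exact sequence
\begin{equation}\label{eq:T1}
 0\longrightarrow T_0/p^k\longrightarrow T_1\longrightarrow T_0\longrightarrow0.
\end{equation}
The map $j:T_0\to T_1$, $t\mapsto Pt\otimes1$, is Galois-equivariant, because $P$ kills $I/I^2$. The class $z_\ell-j(z)\in H^1(\QQ,T_1)$ has trivial image in $H^1(\QQ,T_0)$. So it comes from a class $\kappa_\ell\in H^1(\QQ,T_0/p^k)$, unramified outside $\Sigma$ and $m\ell$.

\emph{Step 2: the local term at $\ell$.} Choose $\Fr_\ell$ to act trivially on $F_\ell$. Put
\[ v=\adj(1-\Fr_\ell)\,z(\Fr_\ell)\in T_0, \]
where $\adj$ is the adjugate, so that $(1-\Fr_\ell)v=Pz(\Fr_\ell)$. Consider the cocycle on $G_{\QQ_\ell}$ given by
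\[ h\longmapsto j(z(h))+(h-1)(v\otimes1). \]
Its projection to $T_0$ is unramified and vanishes at $\Fr_\ell$. So it takes values in $T_0/p^k$, and its value on a suitable generator of tame inertia is $v$.

Since $\loc_\ell z_\ell=0$ and $H^0(\QQ_\ell,T_0)=0$, this cocycle represents $-\loc_\ell\kappa_\ell$. The class $z^*$ is unramified at $\ell$. So the Tate pairing of $\kappa_\ell$ and $z^*$ at $\ell$ is a unit multiple of $\langle v,z^*(\Fr_\ell)\rangle\bmod p^k$.

\emph{Step 3: the other local terms.} Since $p$ splits in $F_\ell$, the map $t\mapsto t\otimes1$ splits \eqref{eq:T1} over $\Qp$. Hence $\loc_p\kappa_\ell$ is the reduction of an $\cO$-linear combination of the localisations of $z_\ell$ at the primes of $F_\ell$ above $p$. By hypothesis, these map into $H^1(\Qp,\cF V_\chi)$. So their $\cO$-valued pairings with $z^*$ vanish.

At each remaining prime, either $z^*$ is locally trivial or both classes are unramified. Global reciprocity now gives
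\begin{equation}\label{eq:recip}
 \bigl\langle\adj(1-\Fr_\ell)\,z(\Fr_\ell),\ z^*(\Fr_\ell)\bigr\rangle\equiv0\pmod{p^k}.
\end{equation}

\emph{Step 4: Chebotarev.} Let $\Omega=K\QQ^\flat(A[p^\infty])$. Take $\tau$ as in (A4), and any $h\in G_\Omega$. The element $\tau h$ fixes $\QQ^\flat$, and $\det(1-\tau h\mid T_0)=0$. So, for every $k$, any prime $\ell$ whose Frobenius approximates $\tau h$ closely enough satisfies the conditions of Step 1. Letting $k\to\infty$ in \eqref{eq:recip}, we obtain
\[ \bigl\langle\adj(1-\tau)\,z(\tau h),\ z^*(\tau h)\bigr\rangle=0. \]
By (A4), $\adj(1-\tau)$ has rank one. Write it as $t\mapsto\varphi(t)v_0$, with $\varphi$ and $v_0$ non-zero. Then for all $h\in G_\Omega$,
\begin{equation}\label{eq:product}
 \varphi\bigl(z(\tau)+\tau z(h)\bigr)\cdot\bigl\langle v_0,\ z^*(\tau)+\tau z^*(h)\bigr\rangle=0.
\end{equation}

The element in (A3) is central in $\Gal(\Omega/\QQ)$, and acts as $-1$ on $V_\chi$ and on $V_\chi^*(1)$. So $\Gal(\Omega/\QQ)$ has no cohomology with these coefficients. Hence $z$ and $z^*$ restrict to non-zero homomorphisms on $G_\Omega$. The spans of their images are $G_\QQ$-stable, and so are the whole spaces by (A2).

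Thus $h\mapsto\varphi(\tau z(h))$ and $h\mapsto\langle v_0,\tau z^*(h)\rangle$ are non-zero homomorphisms. A group is not the union of two proper subgroups, so there is an $h$ at which neither vanishes. At $h^n$, the left-hand side of \eqref{eq:product} is then a polynomial in $n$ of degree exactly $2$. This is a contradiction.
\end{proof}

\subsection{Generation by regulators}

\begin{theorem}\label{thm:generate}
The regulators $s_{m,\chi}$ generate $\overline X_0$ as an $\overline R$-module.
\end{theorem}

\begin{proof}
If not, Nakayama's lemma gives a non-zero functional $\mu$ at $x$ which kills every $s_{m,\chi}$. By Lemma \ref{lem:functional}, all the classes $\mu(z_m^\chi)$ lie in $\Sel_{\cF^{(f)}}(V_\chi)$, and one of them is non-zero. For that pair, Proposition \ref{prop:kolyvagin} says that $\Sel_{\cF^{(f)}}(V_\chi)$ has dimension $4-4=0$. This is a contradiction.
\end{proof}

We can now prove an explicit reciprocity law in singular weight.

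\begin{theorem}\label{thm:ERL}
There is a unique functional $\mu$ at $x$ such that
\[ \mu(s_{m,\chi})=\lambda_{m,\chi}\qquad\text{for all pairs }(m,\chi). \]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:generate}, every element of $\overline X_0$ has the form $\sum_ia_is_i$. By Theorem \ref{thm:relations}, the number $\sum_ix(a_i)\lambda_i$ depends only on that element.
\end{proof}

\section{Application to the Birch--Swinnerton-Dyer conjecture}

\subsection{The Bloch--Kato Selmer group}

\begin{theorem}\label{thm:main}
Let $A/\QQ$ be a modular abelian surface, $\rho$ an odd irreducible two-dimensional Artin representation, and $p$ an admissible prime. If $L(A,\rho,1)\ne0$, then
\[ H^1_{\mathrm f}(\QQ,V_pA\otimes\rho)=0. \]
\end{theorem}

\begin{proof}
Let $\mu$ be the functional of Theorem \ref{thm:ERL}. Then $\mu(s_{1,1})=\lambda_{1,1}\ne0$. By Lemma \ref{lem:functional}(i), the class $\mu(z_1)$ lies in $\Sel_{\cF^{(e)}}(V)$ but not in $\Sel_{\cF^{(f)}}(V)$.

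By Proposition \ref{prop:kolyvagin}, the space $\Sel_{\cF^{(e)}}(V)$ is one-dimensional. Its proper subspace $\Sel_{\cF^{(f)}}(V)=H^1_{\mathrm f}(\QQ,V)$ is therefore zero.
\end{proof}

\subsection{Rational points}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
For Theorem \ref{thmB}, take $A=\operatorname{Res}_{F/\QQ}C$. This surface is modular, by the functorial lift from $\GL_2/F$ to $\GSp_4/\QQ$ (see \cite[\S1.1]{LZ-BSD}), and $L(A,\rho,s)=L(C/F,\rho,s)$.

In either case, $L(A,\rho^\vee,1)$ is the complex conjugate of $L(A,\rho,1)$. So Theorem \ref{thm:main} applies to both $\rho$ and $\rho^\vee$, at the primes supplied by Proposition \ref{prop:admissible}, and for every embedding of $E$. By inflation and restriction,
\[ \Hom_{\Gal(K/\QQ)}\bigl(\rho,\ H^1_{\mathrm f}(K,V_pA)\otimes L\bigr)=H^1_{\mathrm f}(\QQ,V_pA\otimes\rho^\vee)=0. \]
There is an exact sequence of $\Gal(K/\QQ)$-modules
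\[ 0\longrightarrow A(K)\otimes\Qp\longrightarrow H^1_{\mathrm f}(K,V_pA)\longrightarrow V_p\Sha(A/K)\longrightarrow0. \]
So $\rho$ occurs in neither of the outer terms. This proves Theorem \ref{thmA}. Theorem \ref{thmB} follows in the same way, using the extension $KF/F$ and the isomorphism $H^1_{\mathrm f}(\QQ,V_pA\otimes\rho^\vee)=H^1_{\mathrm f}(F,V_pC\otimes\rho^\vee)$ of Shapiro's lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDR} M.~Bertolini, H.~Darmon and V.~Rotger, \emph{Beilinson--Flach elements and Euler systems II: the Birch--Swinnerton-Dyer conjecture for Hasse--Weil--Artin $L$-series}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem{BCGP} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.

\bibitem{BP} G.~Boxer and V.~Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

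\bibitem{GT} T.~Gee and O.~Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem{HJS} C.-Y.~Hsu, Z.~Jin and R.~Sakamoto, \emph{Euler systems for $\GSp_4\times\GL_2$}, arXiv:2011.12894.

\bibitem{KW} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. \textbf{178} (2009).

\bibitem{KLZ} G.~Kings, D.~Loeffler and S.~L.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. \textbf{5} (2017).

\bibitem{LPSZ} D.~Loeffler, V.~Pilloni, C.~Skinner and S.~L.~Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\GSp_4$}, Duke Math. J. \textbf{170} (2021).

\bibitem{LRZ} D.~Loeffler, R.~Rockwood and S.~L.~Zerbes, \emph{Spherical varieties and $p$-adic families of cohomology classes}, arXiv:2106.16082.

\bibitem{LZ-GSp4} D.~Loeffler and S.~L.~Zerbes, \emph{On the Bloch--Kato conjecture for $\GSp(4)$}, arXiv:2003.05960, 2026 version.

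\bibitem{LZ-reg} D.~Loeffler and S.~L.~Zerbes, \emph{On $p$-adic regulators for $\GSp(4)\times\GL(2)$ and $\GSp(4)\times\GL(2)\times\GL(2)$}, arXiv:2011.15098.

\bibitem{LZ} D.~Loeffler and S.~L.~Zerbes, \emph{On the Bloch--Kato conjecture for $\GSp(4)\times\GL(2)$}, arXiv:2106.14511.

\bibitem{LZ-BSD} D.~Loeffler and S.~L.~Zerbes, \emph{On the Birch--Swinnerton-Dyer conjecture for modular abelian surfaces}, arXiv:2110.13102.

\bibitem{MR} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004).

\bibitem{Nekovar} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem{Rouquier} R.~Rouquier, \emph{Caract\'erisation des caract\`eres et pseudo-caract\`eres}, J. Algebra \textbf{180} (1996).

\bibitem{Rubin} K.~Rubin, \emph{Euler systems}, Ann. of Math. Stud. \textbf{147}, Princeton, 2000.

\bibitem{Sawin} W.~Sawin, \emph{Ordinary primes for abelian surfaces}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016).

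\bibitem{Serre72} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem{Serre-IV} J.-P.~Serre, \emph{Lettre \`a Marie-France Vign\'eras du 10/2/1986}, \OE uvres IV, no.~137, Springer, 2000.

\bibitem{Urban} E.~Urban, \emph{Sur les repr\'esentations $p$-adiques associ\'ees aux repr\'esentations cuspidales de $\GSp_{4/\QQ}$}, Ast\'erisque \textbf{302} (2005).

\bibitem{Wiles} A.~Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. \textbf{94} (1988).

\end{thebibliography}

\end{document}
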